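\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmargin=2.8cm,vmargin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{constraint}[thm]{Constraint}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Pow}{Powers}
\DeclareMathOperator{\pow}{powers}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Diff}{Diff}

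\begin{document}

\title{Proper powers, Hofer's geometry and loop rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every closed symplectic surface, including the sphere and the torus, carries Hamiltonian diffeomorphisms that lie arbitrarily far in Hofer's metric from all proper powers at once. In positive genus this remains true after taking the product with any closed symplectic manifold. We also prove the Polterovich--Shelukhin conjecture on the distance to autonomous diffeomorphisms for a class of manifolds containing all smooth hypersurfaces of degree at least $n+2$ in $\C P^{n+1}$.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

How far can a Hamiltonian diffeomorphism be from one that has a root? Polterovich and Shelukhin \cite{PS16} showed that this distance is unbounded on the product of a surface of genus at least four with a symplectically aspherical manifold. We extend their theorem to all surfaces, remove the hypothesis on the second factor in every positive genus, and treat roots of all orders simultaneously. We also obtain a version for a class of simply connected manifolds.

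\subsection{Distance to proper powers}

All manifolds are connected. On a closed symplectic manifold $(X,\omega)$ put $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$. The Hofer distance $d(\phi,\psi)$ is the infimum of $\|H\|$ over Hamiltonians generating $\phi\psi^{-1}$. For $k\geq2$ consider the subsets
\[
\Aut\ \subset\ \Pow_k=\{\psi^k:\psi\in\Ham(X)\}\ \subset\ \Pow=\bigcup_{k\geq2}\Pow_k
\]
of $\Ham(X)$, where $\Aut$ consists of the time-one maps of autonomous Hamiltonians. Let $\aut(X)$, $\pow_k(X)$ and $\pow(X)$ be the suprema over $\Ham(X)$ of the distance to these three sets. Thus $\aut\geq\pow_k\geq\pow$.

\begin{conj}[\cite{PS16}]\label{conj}
Every closed symplectic manifold $X$ of positive dimension has $\aut(X)=+\infty$.
\end{conj}

The main theorem of \cite{PS16} gives $\pow_k(\Sigma\times M)=+\infty$ for each fixed $k$, when $\Sigma$ has genus at least four and $M$ is symplectically aspherical. Here is our main result.

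\begin{thm}\label{thm-powers}
Let $\Sigma$ be a closed oriented surface with an area form.
\begin{enumerate}[label=(\roman*)]
\item Whatever the genus, $\pow(\Sigma)=+\infty$.
\item If the genus is positive, then $\pow(\Sigma\times M)=+\infty$ for every closed symplectic manifold $M$.
\end{enumerate}
\end{thm}

\subsection{Beyond the fundamental group}

The next theorem has a local hypothesis and makes no assumption on $\pi_1(X)$, on $c_1$, or on the periods of $\omega$.

\begin{thm}\label{thm-aut}
Suppose that a closed symplectic manifold $X$ has an open subset symplectomorphic to $W\times F$, where
\begin{itemize}
\item $W$ contains two closed Lagrangian submanifolds with nonzero intersection number, each diffeomorphic to a product of odd-dimensional spheres (for example, two tori);
\item $F$ is a closed symplectic manifold with nonzero Euler characteristic (for example, a point).
\end{itemize}
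Then $\pow_{2^s}(X)\to+\infty$ as $s\to\infty$. In particular $\aut(X)=+\infty$.
\end{thm}

\begin{cor}\label{cor}
Let $Y$ be a projective manifold of complex dimension $n+1\geq2$, with any K\"ahler form, and let $\mathcal L$ be a very ample line bundle on $Y$. Conjecture \ref{conj} holds for every smooth divisor in $|\mathcal L^d|$ if $d\geq n+2$, and also if $n$ is odd and $d\geq3$.
\end{cor}

Examples include the quartic K3 surface, the cubic and quintic threefolds, and all smooth projective hypersurfaces of general type. We do not prove Conjecture \ref{conj} in full, and Theorem \ref{thm-powers} leaves out the products $S^2\times M$; see Section \ref{sec-disc}.

\subsection{Earlier work}

In genus at least four, Zhang \cite{Zh} proved $\pow_p(\Sigma\times M)=+\infty$ for arbitrary $M$ and for primes $p$ that are large in terms of $M$. Polterovich, Shelukhin and Stojisavljevi\'c \cite{PSS} reached further primes for certain monotone $M$, using the action of quantum homology. Chor \cite{Chor} treated powers in genera two and three, and Khanevsky \cite{Kh} proved $\aut(T^2)=+\infty$. Wang \cite{Wa} proved $\pow_k=+\infty$ for symplectically aspherical manifolds containing two Lagrangian tori that meet once, under incompressibility and atoroidality assumptions. Recently Polterovich and Shelukhin \cite{PS26} proved $\aut(S^2)=+\infty$; the maps in their theorem are iterates $f^n$, so they are themselves powers.

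To our knowledge, Theorem \ref{thm-powers} is new for the sphere, for the torus, and for general $M$ with small $k$, and its uniformity in $k$ is new in all cases. All earlier examples for Conjecture \ref{conj} that we know in dimension above two have infinite fundamental group.

We borrow egg-beater maps, loop rotation and the cyclotomic divisibility argument from \cite{PS16}, where the use of rotation is credited to Seidel. The quantum module structure enters as in \cite{PSS}, and twists on a plumbing appear in \cite{Wa}. On the sphere we use the four-disc link of \cite{PS26}, together with the key idea of that paper: in the Floer theory of \cite{CHMSS}, energy bounds the number of half twists by which a braid can change. See \cite{Mo} for an earlier related argument.

\subsection{Constraints on powers}

The following elementary fact is the model for the proof of Theorem \ref{thm-powers}.

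\begin{constraint}
Let $\vartheta:X\to\R/\Z$ have degree one on a free homotopy class $\alpha$. If $\phi=\psi^k$ has finitely many fixed points in the class $\alpha$, their number is divisible by $k$.
\end{constraint}

Indeed, $\psi$ acts on pairs consisting of such a fixed point $x$ and a lift of $\vartheta(x)$ to $\R$, and its $k$-th power is the deck translation $\tau$. This gives a matrix $B$ over $\C(\tau)$ with $B^k=\tau$. Now take determinants.

In positive genus we run this argument in a Floer complex with local coefficients, and use a character of quantum cohomology to reduce $B$ to a scalar. On the sphere there is no map $\vartheta$. Its substitute is an integer-valued degree on the braids that almost commute with a fixed long braid, and the substitute for $B$ is a trace weighted by this degree. For Theorem \ref{thm-aut} we show that one action window contains so many more orbits of one parity than of the other that they cannot all cancel at low energy.

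\medskip\noindent{\sc Organization of the paper:} Section \ref{sec-floer} collects the Floer theory and proves an energy estimate. Section \ref{sec-egg} builds the egg-beater maps. Theorem \ref{thm-powers} is proved in Section \ref{sec-prod} for positive genus, and in Section \ref{sec-sphere}, which can be read independently, for the sphere. Section \ref{sec-count} proves Theorem \ref{thm-aut} and Corollary \ref{cor}.

\section{Floer complexes and loop rotation}\label{sec-floer}

\subsection{The properties we use}

Our conventions are $\iota_{X_H}\omega=-dH$ and $H^{(k)}_t=kH_{kt}$. Let $\K$ be a field of characteristic zero. Let $\Lambda_0$ be the ring of series $\sum c_iT^{e_i}$ with $c_i\in\K$ and $0\leq e_i\to\infty$, with valuation $v$ and maximal ideal $\mathfrak m$. Matrices over $\Lambda_0$ have a Smith normal form. Hence a finite free complex is a sum of pieces $\Lambda_0$ and $\Lambda_0\xrightarrow{T^e}\Lambda_0$; the exponents $e$ are the lengths of the finite bars.

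Fix a set of free homotopy classes in which the $1$-periodic orbits of $H$ are nondegenerate. The Floer complex $CF(H)$ is the free $\Lambda_0$-module on these orbits, graded modulo two by the sign of $\det(1-D\phi_H)$. It depends on an almost complex structure and on auxiliary data. A \emph{trajectory} means a finite-energy solution $u$ of Floer's equation, possibly broken and with sphere bubbles. It is counted with weight $T^{E(u)}$, where $E$ is the energy.

We use the standard properties below. For semipositive $X$ they follow from classical transversality \cite{HS}. In general they rest on the virtual construction, which we take as given; see \cite{FO,FOOO}, and \cite{Us,Zh,BX} for filtrations, non-contractible orbits and rotation. The sign $\simeq$ means chain homotopy over $\Lambda_0$.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A monomial $T^e$ occurs in $\langle\del x,y\rangle$ only if there is a trajectory from $x$ to $y$ of energy $e>0$. The same holds, with $e\geq0$, for the cap operators of classes in $H^*(X)$, and for the continuation maps that change only the almost complex structure and the auxiliary data. The latter maps equal the identity modulo $\mathfrak m$.

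\item\label{F2} There are continuation maps $f:CF(H)\to CF(G)$ and $g:CF(G)\to CF(H)$ such that $gf$ and $fg$ are homotopic to $T^{\|H-G\|}$. They commute with the cap operators up to homotopy.

\item\label{F3} A loop in $\Ham$ based at the identity, or a rotation of the time circle, transports $H$ and all the data. It induces an even isomorphism of complexes, compatible up to homotopy with continuation maps and cap operators. In particular, if $H$ has period $1/k$, then rotation by $1/k$ followed by the change of data is a chain map $B$ with $B^k\simeq1$.

\item\label{F4} Let $K$ be a $C^2$-small Morse function on $M$, and let $Q=H^*(M;\Lambda_0)$ with the quantum product and zero differential. There are chain maps $P:Q\to CF(K)$ and $P':CF(K)\to Q$ whose two composites are homotopic to $T^{\|K\|}$. Up to homotopy they intertwine quantum multiplication with the cap operators.

\item\label{F5} On $\Sigma\times M$, with $\Sigma$ of positive genus, take a split Hamiltonian $H\oplus K$ and a split almost complex structure that is regular on $\Sigma$. Let $x$ be an orbit of $H$ such that all trajectories in $\Sigma$ from $x$ to $x$ are constant. The data can be chosen so that the diagonal block of $\del$ on the generators $x\times y$ is the differential of $CF(K)$. The same holds for the cap operators of classes pulled back from $M$.
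\end{enumerate}

Property \ref{F5} is the only case of the K\"unneth formula that we need. The moduli spaces it concerns are literally those of $M$, and the linearized operator in the $\Sigma$-direction is invertible. This family of spaces is closed under passing to boundary strata. One therefore uses on it the obstruction spaces and perturbations of $M$, and extends them inductively to the other moduli spaces.

\subsection{Twisted coefficients}\label{sec-twist}

Let $\vartheta:X\to\R/\Z$ have degree one on $\alpha$, and take $\K=\C(\tau)$. As generators in the class $\alpha$ use pairs $(x,\xi)$, where $\xi\in\R$ lifts $\vartheta(x(0))$, with the relation $(x,\xi+1)=\tau\cdot(x,\xi)$. A cylinder $u$ transports $\xi$ along $s\mapsto u(s,0)$.

This is a local system on the loop space, so the properties above persist, with one change. Based loops in $\Ham$ do not move $x(0)$, but rotation by $c$ transports $\xi$ along $x|_{[0,c]}$. A full turn thus acts by $\tau$, and \ref{F3} becomes
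\begin{equation}\label{eq-root}
B^k\simeq\tau .
\end{equation}

\subsection{An energy estimate}

The next lemma lets us work as if $\omega$ were exact. It is in the spirit of locality results such as \cite{GT}. Fix a compatible almost complex structure $J_0$. From now on all almost complex structures in Hamiltonian Floer theory lie in a fixed small $C^0$-neighbourhood of $J_0$.

\begin{lma}\label{lma-energy}
Let $\theta$ be a $1$-form on $X$. There is $c>0$, depending only on $\omega$, $J_0$ and $\theta$, with the following property. Let $H$ satisfy $\iota_{X_H}d\theta=-dH$, and put
\[
\A(\gamma)=\int_0^1H_t(\gamma(t))\,dt-\int_\gamma\theta .
\]
Then there is a function $\widetilde\A$ of $\A$, with $|\widetilde\A-\A|\leq1$, such that for every $H'$ sufficiently $C^1$-close to $H$, every trajectory $u$ of $H'$ from $x$ to $y$ satisfies
\[
E(u)\geq c\,|\widetilde\A(x)-\widetilde\A(y)|.
\]
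\end{lma}

\begin{proof}
The hypothesis gives $d\A_\gamma(\zeta)=\int_0^1d\theta(\dot\gamma-X_H,\zeta)\,dt$. The periodic orbits near a given one lie in a smooth finite-dimensional family of loops, obtained by closing up flow lines, and they are critical points of $\A$ on this family. By Sard's theorem the compact set of their values has measure zero. Cover it by a finite union $\mathcal U$ of open intervals of total length less than $1$. Put $\widetilde\A=\Psi\circ\A$, where $\Psi(t)=\int_0^t1_{\R\setminus\mathcal U}$.

A sequence of loops with $\|\dot\gamma-X_H\|_{L^2}\to0$ has a subsequence converging in $W^{1,2}$ to a periodic orbit. So $\|\dot\gamma-X_H\|_{L^2}$ has a positive lower bound on $\{\A\notin\mathcal U\}$. If $H'$ is close to $H$, then $\|\dot\gamma-X_H\|_{L^2}\leq2\|\dot\gamma-X_{H'}\|_{L^2}$ on this set. Along a solution of Floer's equation for $H'$ we have $\del_tu-X_{H'}=J\del_su$. Hence, for almost all $s$,
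\[
\Big|\frac{d}{ds}\widetilde\A(u(s,\cdot))\Big|\leq\mathrm{const}\cdot\|d\theta\|_{C^0}\,\|\del_su\|_{L^2}^2 .
\]
Integrate, and add over the levels of a broken trajectory. Bubbles only add energy.
\end{proof}

\section{An egg-beater on a plumbing}\label{sec-egg}

Let $L_1,L_2\subset W$ be transverse Lagrangians, and identify $L_i$ with a product of $l_i$ round unit spheres of odd dimension. Near each intersection point choose Darboux coordinates with $\omega=dp\wedge dq$, $L_1=\{p=0\}$ and $L_2=\{q=0\}$. Choose thin Weinstein neighbourhoods of $L_1$ and $L_2$ in which $(q,p)$ and $(p,-q)$, respectively, are cotangent coordinates.

On the overlap, the two Liouville forms differ by $d\langle p,q\rangle$. So $\omega$ has a primitive $\theta$ on the union that differs from each Liouville form by the differential of a bounded function. Extend $\theta$ by a cut-off. Lemma \ref{lma-energy} then applies to all Hamiltonians supported in the union, and to their pull-backs to $W\times F$.

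Fix a smooth even function $\kappa$ with $\kappa(x)=|x|$ for $|x|\geq1$ and $\kappa''>0$ on $(-1,1)$. Fix a small $r>0$. Let $m$ be a large integer, put $\lambda=\pi mr$, and take $\delta\ll r/m$. On $T^*L_i$, with momenta $p_1,\dots,p_{l_i}$ in the factors, define
\[
s=\sum_j\delta\kappa(|p_j|/\delta),\qquad
f(s)=\tfrac12\Big(s-r-\delta\kappa\big((s-r)/\delta\big)\Big),\qquad
G_i=\pi m f(s).
\]
Thus $G_i$ is a smoothed cone of depth $\lambda$, supported in $U_i=\{\sum|p_j|<2r\}$. Put $\nu=f'(s)\in[0,1]$. Then $\nu=1$ for $s\leq r-\delta$ and $\nu=0$ for $s\geq r+\delta$.

Let $K_i$ be a Killing field on $L_i$ that is a sum of Killing fields on the factors, and let $\sigma_i$ be its time-one map. Let $H_i$ be the sum of $G_i$ and a fixed cut-off of $\langle p,K_i\rangle$, unchanged on $U_i$. Our egg-beater is $\phi=\phi_{H_2}\phi_{H_1}$. It is generated by the smooth concatenation $H$ of $H_1$ and $H_2$.

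Call a time-one flow line of $H_1$ or $H_2$ an \emph{arc}. The number $\nu$ is constant along each arc. An arc with $\nu>0$ lies in $U_i$. Its endpoint is obtained by following, in the $j$-th factor, the geodesic in the direction $p_j$ for the length
\begin{equation}\label{eq-length}
\ell_j=\pi m\,\nu\,\kappa'(|p_j|/\delta),
\end{equation}
and then applying $\sigma_i$.

Below, $O(1)$ denotes a quantity bounded independently of $m$ and $\delta$. Since $|x\kappa'(x)-\kappa(x)|\leq1$, the contribution of an arc to $\A$ is
\begin{equation}\label{eq-action}
G_i-\sum_j|p_j|\,\ell_j+O(1)=\pi m\big(\nu(s-r)-\nu s\big)+O(1)=-\lambda\nu+O(1).
\end{equation}

\section{Products with a surface of positive genus}\label{sec-prod}

We prove Theorem \ref{thm-powers}(ii). Taking $M$ to be a point also gives (i) in positive genus.

\medskip\noindent{\sc Step 1: four orbits.}
Apply Section \ref{sec-egg}, with $K_i=0$, to two simple closed curves $L_1,L_2\subset\Sigma$ crossing once. Identify them with $\R/2\pi\Z$ so that $q$ and $p$ are arc-length parameters near the crossing, and write $G=G_1=G_2$. Let $\alpha$ be the class of $L_1$ followed by $L_2$. The classes $[L_1]$ and $[L_2]$ are part of a basis of $H_1(\Sigma;\Z)$, so there is a map $\vartheta:\Sigma\to\R/\Z$ of degree one on $\alpha$.

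An orbit in the class $\alpha$ has two nonconstant arcs, so both its junctions lie in the square $U_1\cap U_2$. The first arc preserves $p$ and the second preserves $q$. Hence each arc is closed and winds once, which means that $G'(p)=G'(-q)=2\pi$.

The equation $G'=2\pi$ has two solutions. One has $\nu=1$ and $G''>0$, and the other has $\nu=2/m$ and $G''<0$. We get four orbits $x_0,x_1,x_1',x_2$. By \eqref{eq-action} their actions are $-2\lambda$, $-\lambda$, $-\lambda$, $0$, up to $O(1)$.

The linearized flow is a concatenation of two shears of sizes $a=G''(p)$ and $b=G''(-q)$, and $\det(1-D\phi)=ab\neq0$. Scaling $(a,b)$ towards zero preserves nondegeneracy and leads to the flow of a small multiple of $ap^2+bq^2$. So the Conley--Zehnder indices are $0,1,1,2$. They are well defined, because $c_1(\Sigma)$ vanishes on every torus mapped to $\Sigma$.

\medskip\noindent{\sc Step 2: the shape of the complex.}
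Choose a regular almost complex structure on $\Sigma$, so that nonconstant trajectories in the class $\alpha$ strictly lower the index. By Lemma \ref{lma-energy} they have energy at least $E=c\lambda-O(1)$.

Let $K$ be a $C^2$-small Morse function on $M$. Let $C$ be the complex of $H\oplus K$ in the class $\alpha$, for a split almost complex structure and with the twisted coefficients of Section \ref{sec-twist}. Trajectories project to trajectories in $\Sigma$. By \ref{F1} and \ref{F5}, the module $C$ is a sum of four blocks $C_x\cong CF(K)$ with these properties:
\begin{itemize}
\item $C_{x_0}$ is a subcomplex and $C_{x_2}$ is a quotient complex;
\item modulo $T^E$, the differential and the cap operators of classes from $M$ are block diagonal.
\end{itemize}
Moreover $H(C)$ is a torsion module. This follows from \ref{F2}, by comparison with a $C^2$-small Hamiltonian, which has no orbits in the class $\alpha$.

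\medskip\noindent{\sc Step 3: a root gives a family of matrices.}
Suppose that $\psi^k$, with $k\geq2$, is generated by a Hamiltonian $\widehat H$ with $\|\widehat H-H\oplus K\|=\eps$. After an arbitrarily small perturbation, $\psi^k$ is nondegenerate. If $H_\psi$ generates $\psi$, then $\widehat H$ and $H_\psi^{(k)}$ differ by a loop in $\Ham$. By \ref{F3} and \eqref{eq-root}, the complex $CF(\widehat H)$ has an even homotopy equivalence $B$ with $B^k\simeq\tau$, commuting with cap operators up to homotopy. With $f,g$ as in \ref{F2}, put $c_j=gB^jf:C\to C$ for $j\in\Z$.

Reduce modulo $T^E$, apply the maps of \ref{F4} in each block, and put $\gamma_j=P'c_jP$. These are even endomorphisms of $(Q/T^EQ)^4$ that commute with quantum multiplication. With $e=\eps+\|K\|$ they satisfy
\begin{equation}\label{eq-gamma}
\gamma_i\gamma_j=T^e\gamma_{i+j},\qquad\gamma_0=T^e,\qquad\gamma_k=\tau T^e .
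\end{equation}
The component of $\gamma_j$ from $x_0$ to $x_2$ vanishes. Indeed, it is the reduction of the chain map
\[
Q\to C_{x_0}\subset C\xrightarrow{\,c_j\,}C\to C_{x_2}\to Q ,
\]
which is zero because $H(C)$ is torsion and $Q$ is torsion free.

\medskip\noindent{\sc Step 4: reduction to a scalar.}
The algebra $Q$ is defined over the Novikov ring with coefficients in $\C$. That ring is integrally closed, and its fraction field is algebraically closed. Hence there is a homomorphism of $\Lambda_0$-algebras $Q\to\Lambda_0$. It kills the odd classes, since they square to zero.

Extending scalars along it turns the $\gamma_j$ into $4\times4$ matrices over $\Lambda_0/T^E$. By parity and Step 3, each of them multiplies the basis vector $x_0$ by a scalar $b_j$. These scalars satisfy \eqref{eq-gamma}.

Assume that $3e<E$. From $b_jb_{-j}=T^{2e}$ we get $v(b_j)\leq2e$ for all $j$. So both sides of $b_ib_j=T^eb_{i+j}$ are nonzero modulo $T^E$, and the leading coefficients of the $b_j$ define a homomorphism $\Z\to\C(\tau)^\times$. It sends $k$ to $\tau$. But $\tau$ has no $k$-th root in $\C(\tau)$.

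Therefore $3e\geq E$. Letting $\|K\|\to0$ gives
\[
d(\phi\times\mathrm{id}_M,\Pow)\geq c\lambda/3-O(1),
\]
and the right-hand side tends to infinity with $m$. \qed

\section{The sphere}\label{sec-sphere}

Fix $\eps>0$. We construct $\phi\in\Ham(S^2)$ with $d(\phi,\Pow)\geq\eps$.

\subsection{Approximate centralizers in the modular group}

Let $\Gamma=PSL_2(\Z)=\langle a,b\mid a^2=b^3=1\rangle$, where $ab$ is the standard parabolic element. Let $\dist$ be the bi-invariant word metric for the set of all conjugates of $(ab)^{\pm1}$. Put
\[
Z_R(w)=\{\beta\in\Gamma:\dist(\beta w,w\beta)\leq R\}.
\]
The proof of the next lemma adapts Rhemtulla's method of counting gaps \cite{Rh}.

\begin{lma}\label{lma-group}
For every integer $R\geq1$ there are $w\in\Gamma$ and a function $\deg:Z_R(w)\to\Z$, with $\deg w=1$, such that for all $\beta,\beta'\in Z_R(w)$:
\begin{enumerate}[label=(\alph*)]
\item $\deg(\beta\beta')=\deg\beta+\deg\beta'$ if $\beta\beta'\in Z_R(w)$;
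\item $\deg\beta=\deg\beta'$ if $\dist(\beta,\beta')\leq R$.
\end{enumerate}
\end{lma}

\begin{proof}
The exponents of $b$ in the reduced word of $g\in\Gamma$ form a sequence of signs. A \emph{run} is a maximal block of equal signs. Read the runs from left to right. Write $x_i^{\pm1}$ for a run of length $i\geq2$ and sign $\pm$, and write nothing for a run of length one. This defines a map $\rho$ from $\Gamma$ to the free group on $x_2,x_3,\dots$, with $\rho(g^{-1})=\rho(g)^{-1}$ and $\rho(ab)=1$.

For any $g,h\in\Gamma$, the equality $\rho(gh)=\rho(g)\rho(h)$ holds after killing at most nine generators. Indeed, the sign sequences of $g$, $h$ and $gh$ have the form $S_1*S$, $\bar S*S_2$ and $S_1*S_2$. Here $\bar S$ is $S$ reversed and negated, and each $*$ stands for at most one sign. Each of the three concatenations removes at most two runs and creates at most one run of length at least two.

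Take $N>100(R+1)$ and $w=\prod_{i=2}^{N+1}(ab)^i(ab^{-1})$, so that $\rho(w)=x_2\cdots x_{N+1}$. If $\dist(g,1)\leq R$, then $g$ is built from its conjugates of $(ab)^{\pm1}$ by at most $3R$ multiplications. So $\rho(g)$ becomes trivial after killing at most $27R$ generators.

If $\beta\in Z_R(w)$, then $\beta w=w\beta g$ for such a $g$. After killing at most $27(R+1)$ generators, $\rho(\beta)$ therefore commutes with $\rho(w)$. The latter is then a nonempty product of distinct free generators, so it generates its own centralizer. Hence the exponent sum of $x_i$ in $\rho(\beta)$ takes one and the same value for all but $27(R+1)$ of the indices $i\in\{2,\dots,N+1\}$. Call this value $\deg\beta$.

In each of (a) and (b), at most $81(R+1)+9<N$ indices are exceptional. Any other index gives the claim.
\end{proof}

\subsection{Labelled complexes and their traces}\label{sec-trace}

Fix $q\in(1/5,1/4)$ and put $\eta=(5q-1)/6>0$. A \emph{labelled complex} is a finite-dimensional $\F_2$-vector space with a differential and a basis, in which each basis vector $x$ has a label $\beta(x)\in\Gamma$ and an action $\A(x)\in\R$. In tensor products, labels multiply and actions add.

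A linear map $f$ between labelled complexes has \emph{size at most $s$} if
\begin{equation}\label{eq-size}
\langle fx,y\rangle\neq0\quad\Longrightarrow\quad\eta\dist(\beta(x),\beta(y))\leq\A(x)-\A(y)+s .
\end{equation}
It has \emph{twisted size at most $s$} if this holds with $w^{-1}\beta(x)w$ in place of $\beta(x)$. Since $\dist$ is bi-invariant, sizes add under composition and under tensor product. The size of a sum is at most the largest size of a term.

We call a map \emph{bounded}, or \emph{twisted bounded}, if its size, or twisted size, is at most a constant depending only on $\eps$. All our differentials will be bounded. Only finitely many such constants occur in the proof, and none depends on $w$. We choose $R$ so that $\eta R$ exceeds all of them, and then take $w$ from Lemma \ref{lma-group}.

If $\Phi$ is a twisted bounded endomorphism and $\langle\Phi x,x\rangle\neq0$, the actions cancel in \eqref{eq-size}, so $\beta(x)\in Z_R(w)$. We can therefore define an analogue of the Reidemeister trace of fixed point theory:
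\[
\Tr\Phi=\sum_x\langle\Phi x,x\rangle\,\tau^{\deg\beta(x)}\in\F_2[\tau^{\pm1}].
\]
For a chain map, its value at $\tau=1$ is the ordinary trace on homology.

Say that $C$ is \emph{dominated} by $C'$ if, after adding a constant to the actions in $C'$, there are bounded chain maps $f_l:C\to C'$ and $g_l:C'\to C$ and a bounded map $h$ with
\[
1=\sum_lg_lf_l+\del h+h\del .
\]
This relation is transitive and is compatible with tensor products.

\begin{lma}\label{lma-trace}
Let $\Phi,\Phi'$ be twisted bounded chain endomorphisms of labelled complexes $C,C'$.
\begin{enumerate}[label=(\alph*)]
\item $\Tr(\Phi\otimes\Phi')=\Tr\Phi\cdot\Tr\Phi'$.
\item If $C$ is dominated by a complex all of whose labels equal $w^e$, where $e\in\{0,-1\}$, then $\Tr\Phi\in\F_2\cdot\tau^e$.
\end{enumerate}
\end{lma}

\begin{proof}
Part (a) follows from Lemma \ref{lma-group}(a).

For (b), we first show that $\Tr(gf)=\Tr(fg)$ if $f$ is bounded and $g$ is twisted bounded. Suppose $\langle fx,y\rangle\langle gy,x\rangle\neq0$. Adding the two inequalities \eqref{eq-size} gives
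\[
\dist(\beta(x),\beta(y))+\dist(w^{-1}\beta(y)w,\beta(x))\leq R .
\]
So both labels lie in $Z_R(w)$, and they have the same degree by Lemma \ref{lma-group}(b). This proves the claim.

In particular $\Tr(\Phi\del h)=\Tr(\del\Phi h)=\Tr(\Phi h\del)$. Therefore $\Tr\Phi=\sum_l\Tr(f_l\Phi g_l)$, and each term is a multiple of $\tau^e$.
\end{proof}

\subsection{Floer complexes in the symmetric product}

Normalize the area of $S^2$ to be one, and fix four disjoint closed discs of area $q$. Let $\Delta$ be the diagonal in $\mathrm{Sym}^4S^2\cong\C P^4$, and let $Y$ be its complement. Let $\T\subset Y$ be the product of the four boundary circles.

We use the Floer theory of \cite{CHMSS}, in the setting recalled in \cite[Section 3]{PS26}. For a given $\psi$ and $k$, only finitely many tori and isotopies occur below, and the tori stay in a compact part of $Y$. In a small neighbourhood of $\Delta$ we smooth the symplectic form and keep the complex structure standard. We also cut off the Hamiltonians $\sum H(z_i)$ so that they are spatially constant there. The cut-off Hamiltonian has norm at most $4\|H\|$, and all curves meet $\Delta$ positively. We quote two facts.

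\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} A disc $u$ with boundary on $\T$ satisfies $\omega(u)+\eta\,u\cdot\Delta=\frac q2\mu(u)$, where $\mu$ is the Maslov index \cite[Lemma 4.21]{CHMSS}.
\item\label{S2} The disc potential of $\T$ is $z_1+z_2+z_3+z_4+(z_1z_2z_3z_4)^{-1}$ \cite[Theorem 5.11]{CHMSS}.
\end{enumerate}

By \ref{S1} and positivity, index bounds energy, and nonconstant holomorphic discs have Maslov index at least two. So monotone Floer theory over $\F_2$ applies to the tori $\psi\T$, $\psi\in\Ham(S^2)$. It provides complexes $C(L,L')$, defined with small Hamiltonian perturbations and with the Novikov variable set to $1$. It also provides operations counting discs with incoming and outgoing ends, subject to the usual gluing relations \cite[Section 8]{Se}, \cite[Section 2]{Sher}.

The potential in \ref{S2} is critical at $(1,1,1,1)$. Therefore $\cR=HF(\T,\T)$ is the Clifford algebra of a quadratic form on $\F_2^4$ whose polar form is the Hessian of the potential \cite{Cho,BC,Sm}. Modulo two, this Hessian has zeros on the diagonal and ones elsewhere, so it is nondegenerate. Thus $\cR$ is central simple, and $\cR^{op}\otimes\cR=\mathrm{End}_{\F_2}(\cR)$ is simple. By Hamiltonian invariance, each $HF(L,L)$ is isomorphic to $\cR$, and each $HF(L,L')$ is isomorphic to $\cR$ as a bimodule.

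\medskip\noindent\emph{Labels.}
Fix a configuration $P\in\T$. The mapping class group of $(S^2,P)$ surjects onto $\Gamma$, and half twists map to conjugates of $(ab)^{\pm1}$ \cite[Section 2.2.5]{FM}. Let $\mathcal K$ be the kernel of $\Diff^+(S^2,P)\to\Gamma$. Then $\widetilde Y=\Diff^+(S^2)/\mathcal K$ is a covering of $Y$ with deck group $\Gamma$. The group $\Ham(S^2)$ acts on $\widetilde Y$ and commutes with $\Gamma$.

Loops in $\T$ are contractible in $Y$, so $\T$ lifts. A \emph{marked torus} is a torus $\psi\T$ with a chosen lift. Both $\Ham(S^2)$ and $\Gamma$ act on marked tori, and we fix a marking of $\T$. A generator of $C(L,L')$ is a path in $Y$ from $L$ to $L'$. Its label is the element $\beta$ such that the lift starting on $L$ ends on $\beta L'$.

The monodromy around the smooth part of $\Delta$ is a half twist. So for a curve $u$ counted by any of our operations, the products of the incoming and of the outgoing labels are at distance at most $u\cdot\Delta$. This is the observation behind \cite[Section 4]{PS26}.

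\medskip\noindent\emph{Actions.}
Join each torus to a base point by a framed path in $Y$, and cap each generator $x$. Let $\A(x)$ be its action, with area measured by $\omega(u)+\eta\,u\cdot\Delta$, minus $q/2$ times its index. By \ref{S1} this does not depend on the cap. The energy and index formulas then give
\[
\eta\,u\cdot\Delta\leq\sum_{\mathrm{in}}\A-\sum_{\mathrm{out}}\A+c_0 ,
\]
where $c_0$ depends only on the number of ends and the Fredholm index of $u$. Hence the differentials, the operations and the gluing homotopies used below are bounded.

We define $C(L,L)$ using a $C^2$-small Morse function. Its labels are then trivial, and its actions are bounded by a universal constant.

Call two marked tori \emph{close} if some element of $\Ham(S^2)$ of norm less than $\eps$ carries one to the other. Replacing $L$ or $L'$ by a close marked torus gives continuation maps in both directions. By the standard energy estimate, their sizes add up to at most $4\eps+c_0$, and the homotopies between their composites and the identity obey the same bound. In particular, each of the two complexes dominates the other.

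\begin{lma}\label{lma-dom}
For any three marked tori, $C(L_1,L_2)\otimes C(L_2,L_3)$ is dominated by $C(L_1,L_3)$.
\end{lma}

\begin{proof}
For $c,c'\in C(L_2,L_2)$, let $\mathsf R_c$ be right multiplication on $C(L_1,L_2)$, and let $\mathsf L_{c'}$ be left multiplication on $C(L_2,L_3)$. These maps are bounded. So are the homotopies expressing associativity, unitality and independence of representatives. Thus $c\otimes c'\mapsto\mathsf R_c\otimes\mathsf L_{c'}$ is a unital action of $\cR^{op}\otimes\cR$ on the tensor product, up to bounded homotopy.

Consider discs with two adjacent inputs and two adjacent outputs, with boundary conditions $L_1,L_2,L_3,L_2$ in cyclic order. Their moduli space of domains is an interval. At one end the sides $L_1$ and $L_3$ are pinched together. This gives $\mathsf d\,\mathsf p$, where
\[
C(L_1,L_2)\otimes C(L_2,L_3)\xrightarrow{\ \mathsf p\ }C(L_1,L_3)\xrightarrow{\ \mathsf d\ }C(L_1,L_2)\otimes C(L_2,L_3)
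\]
are the product and the coproduct. At the other end the two sides $L_2$ are pinched together. This gives the action of the element $\Pi\in\cR^{op}\otimes\cR$ that counts discs with two outputs. So these two maps are boundedly homotopic.

The element $\Pi$ is the copairing of Poincar\'e duality, so it is nonzero. As the algebra is simple, we can write $1=\sum_lP_l\Pi P_l'$. The maps $f_l=\mathsf pP_l'$ and $g_l=P_l\mathsf d$ give the domination.
\end{proof}

\begin{lma}\label{lma-Phi}
Let $\chi\in\Ham(S^2)$. Suppose that $\chi L$ is close to $wL$ and $\chi L'$ is close to $wL'$. Then $C(L,L')$ has a twisted bounded chain endomorphism whose trace on homology is $1$.
\end{lma}

\begin{proof}
The cut-off of $\chi$ identifies $C(L,L')$ with $C(\chi L,\chi L')$, preserving labels and shifting actions by a constant. Compose this with continuation to $C(wL,wL')$. The last complex is $C(L,L')$ with its labels conjugated by $w$. We obtain a quasi-isomorphism $\Phi_0$ of $C(L,L')$, of some twisted size $s_1$. It has a homotopy inverse of size $s_2$, twisted by $w^{-1}$, with $s_1+s_2\leq8\eps+2c_0$.

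The homotopy inverse is not nilpotent, since $HF(L,L')\neq0$. So its matrix has a closed cycle of nonzero entries. Adding \eqref{eq-size} along this cycle gives $s_2\geq0$. Hence $\Phi_0$ is twisted bounded.

Finally, every linear endomorphism of $HF(L,L')$ is a sum of composites of left and right multiplications, and these are bounded. Composing $\Phi_0$ with a suitable such sum makes the trace equal to $1$.
\end{proof}

\subsection{The end of the proof of Theorem \ref{thm-powers}}

By Moser's argument, every mapping class of $(S^2,P)$ is realized by an area-preserving diffeomorphism permuting the four discs. Such a diffeomorphism is Hamiltonian. So we can choose $\phi\in\Ham(S^2)$ with $\phi\T=w\T$ as marked tori.

Suppose that $d(\phi,\psi^k)<\eps$ for some $k\geq2$. Put $\chi=\psi^k$, and for $0\leq i,j\leq k$ put $L_i=\psi^i\T$ and $C_{ij}=C(L_i,L_j)$. The torus $\chi L_i=\psi^i\chi\T$ is close to $\psi^i\phi\T=wL_i$. Lemma \ref{lma-Phi} therefore gives an endomorphism $\Phi_{ij}$ of each $C_{ij}$, with a bound independent of $i$, $j$ and $k$.

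By Lemma \ref{lma-dom}, applied twice, $C_{ij}\otimes C_{jl}\otimes C_{li}$ is dominated by $C_{ii}$, whose labels are trivial. By Lemma \ref{lma-trace}, the product of the three traces lies in $\F_2$. Its value at $\tau=1$ is $1$, so
\begin{equation}\label{eq-triple}
\Tr\Phi_{ij}\cdot\Tr\Phi_{jl}\cdot\Tr\Phi_{li}=1 .
\end{equation}
Each trace is thus a unit of $\F_2[\tau^{\pm1}]$, say $\Tr\Phi_{ij}=\tau^{e(i,j)}$. Clearly $e(i,i)=0$, and \eqref{eq-triple} gives $e(i,l)=e(i,j)+e(j,l)$.

Equation \eqref{eq-triple} requires no compatibility between its three factors. Varying one factor shows that $e(i,j)$ depends neither on the choice of $\Phi_{ij}$ nor on the Floer data. The cut-off of $\psi$ identifies $C_{i,i+1}$ with $C_{i+1,i+2}$, preserving labels and shifting actions by a constant. Hence $e(i,i+1)$ is independent of $i$, and
\[
e(0,k)=k\,e(0,1).
\]
On the other hand, $L_k=\chi\T$ is close to $w\T$. So $C_{0k}$ is dominated by $C(\T,w\T)$, all of whose labels equal $w^{-1}$. Lemma \ref{lma-trace}(b) gives $e(0,k)=-1$, which is not divisible by $k$. This contradiction shows that $d(\phi,\Pow)\geq\eps$. \qed

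\section{Counting orbits and the proof of Theorem \ref{thm-aut}}\label{sec-count}

In this section $\K=\Q$, the coefficients are untwisted, and all free homotopy classes are included.

\subsection{A criterion for a long bar}

\begin{lma}\label{lma-hall}
Let $C$ be a finite free $\Z_2$-graded complex over $\Lambda_0$ with a homogeneous basis. Let $\mathcal P$ be a set of basis vectors of one parity and $\mathcal O$ a set of basis vectors of the other parity, with $|\mathcal P|>|\mathcal O|$. Suppose that all entries of $\del$, in either direction, between $\mathcal P$ and the complement of $\mathcal O$ are divisible by $T^E$. Then $T^eH(C)\neq0$ for every $e<E$.
\end{lma}

\begin{proof}
Let $D:\langle\mathcal P\rangle\to\langle\mathcal O\rangle$ and $D':\langle\mathcal O\rangle\to\langle\mathcal P\rangle$ be the blocks of $\del$. Since $\del^2=0$, the product $D'D$ is divisible by $T^{2E}$. Let $n$ and $n'$ count the elementary divisors of $D$ and $D'$ of valuation less than $E$. The Smith normal form of $D$ exhibits a summand of $\langle\mathcal O\rangle$ of rank $n$ on which $D'$ vanishes modulo $T^E$. Hence $n+n'\leq|\mathcal O|$.

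Modulo $T^E$, the map $D$ vanishes on a summand of $\langle\mathcal P\rangle$ of rank $|\mathcal P|-n$. Likewise the transpose of $D'$ vanishes on a summand of the dual of rank $|\mathcal P|-n'$. These ranks add up to more than $|\mathcal P|$. So the two summands contain a vector $z$ and a covector $\zeta$ with $\zeta(z)=1$. Extend $\zeta$ by zero. Then $\del z$ and $\zeta\del$ are divisible by $T^E$.

If $T^eH(C)=0$, then $T^e=\del h+h\del$ for some $h$. Applying this to $z$ and evaluating $\zeta$ gives $e\geq E$.
\end{proof}

\subsection{Detecting periodic points}

Make $L_1$ and $L_2$ transverse. Let $N$ be the number of their intersection points and $I\neq0$ their intersection number. We make the following choices in Section \ref{sec-egg}, for each $L=L_i$ with $l=l_i$.

Pick $o\in L$, and choose $\sigma=\sigma_i$ so that the distance from $o$ to $\sigma^{-1}o$ in the $j$-th factor is $\pi j/(l+1)$. Choose the identification of $L$ with a product of spheres so that all the intersection points lie in a small ball $O$ around $o$.

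Let $q,q'\in O$ and $\mu\in\Z_{\geq0}^l$. There is exactly one geodesic from $q$ to $\sigma^{-1}q'$ whose lengths in the factors satisfy $\pi\mu_j<\ell_j<\pi(\mu_j+1)$. These lengths stay away from one another and from $\pi\Z$. The functions $\ell_j-\pi\mu_j$ of $(q,q')$, and the initial and final directions in the $j$-th factor, depend only on the parity of $\mu_j$. So their $C^1$-norms are bounded independently of $\mu$.

For such lengths and small $\delta$, equation \eqref{eq-length} is solvable exactly when all $\mu_j<m$. It then has two solutions.
\begin{itemize}
\item The \emph{inner} solution has $\nu=1$ and $|p_j|=\delta(\kappa')^{-1}(\ell_j/\pi m)$.
\item The \emph{outer} solution has $0<\nu<1$. Then $|s-r|<\delta$, so $|p_{j_*}|\geq\delta$ for some $j_*$. By \eqref{eq-length}, $j_*$ is the unique index maximizing $\ell_j$, and $\nu=\ell_{j_*}/\pi m$. This determines $s$, then $|p_j|=\delta(\kappa')^{-1}(\ell_j/\ell_{j_*})$ for $j\neq j_*$, and finally $|p_{j_*}|$.
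\end{itemize}
In both cases $|p_j|$ equals $0$ or $r$, plus $\delta$ times a smooth function of $(q,q')$ that is independent of $\delta$. Hence, once $\delta$ is small in terms of $m$, the initial and final momenta $p(q,q')$ and $p'(q,q')$ of the arc have $C^1$-norm at most $C_0r$. The constant $C_0$ is independent of $m$, $\mu$ and $r$.

An orbit of $H^{(2)}$ in $W$ consists of four arcs. A \emph{symbol} is a choice of intersection points $y_1,\dots,y_4$, together with a choice, for each arc, of $\mu\in\{0,\dots,m-1\}^{l_i}$ and of the inner or outer solution. Put $D=2(l_1+l_2)$, so that there are $16N^4m^D$ symbols.

\begin{lma}\label{lma-orbits}
Let $r$ be small, independently of $m$, and let $\delta$ be small in terms of $m$. The orbits of $H^{(2)}$ in $W$ whose four arcs have $\nu>0$ are nondegenerate and correspond bijectively to symbols. The signed count of the orbits with four inner arcs is $\pm I^4m^D$.
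\end{lma}

\begin{proof}
The junctions of such an orbit lie in $U_1\cap U_2$, hence near intersection points $y_t$, $t\in\Z/4$. So the orbit has a symbol. Let the $t$-th arc run from $(q_t,p_t)$ to $(q_t',p_t')$, in the cotangent coordinates of its own Lagrangian. For a given symbol, the orbit equations are
\begin{equation}\label{eq-junction}
q_{t+1}=\pm p_t'(q_t,q_t'),\qquad q_t'=\mp p_{t+1}(q_{t+1},q_{t+1}'),
\end{equation}
with signs alternating in $t$. The right-hand sides have $C^1$-norm at most $C_0r$. For small $r$ they define a contraction of a product of coordinate balls, so there is exactly one solution.

In the variables $(q_t,q_t')$, the linearization of \eqref{eq-junction} is close to a fixed invertible map. In the variables $(q_t,p_t)$, its determinant is $\det(1-D\phi^2)$, up to a universal sign. So the orbit is nondegenerate, and its sign is a universal sign times $\prod_t\operatorname{sign}\det(\del q_t'/\del p_t)$.

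For an inner arc, the map $p\mapsto q'$ is $\sigma\circ\exp_q\circ\,\del_pG_i$, and it preserves orientation. Indeed, the fibrewise Hessian of $G_i$ is positive definite there. Also, on $S^d$ with $d$ odd, the Jacobian $(\sin\ell/\ell)^{d-1}$ of the exponential map is positive. So only the orientations of the charts contribute to the sign. Each junction contributes the orientations of its charts on $L_1$ and on $L_2$, and their product is the local intersection sign, up to a universal sign. Thus the sign of the orbit is $\pm\prod_t\operatorname{sign}(y_t)$, with a universal $\pm$. Summing over the $y_t$ and the multi-indices gives the count.
\end{proof}

Fix a small $\varepsilon>0$. Let $S_0$ be the set of orbits with four inner arcs. Let $S_1$ be the set of all other orbits with $\sum_t(1-\nu_t)\leq\varepsilon$. An orbit in $S_1$ has an outer arc with $\max_j\mu_j\geq(1-\varepsilon)m-1$. Therefore
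\[
|S_1|\leq64(l_1+l_2)(\varepsilon+1/m)\,N^4m^D .
\]
The rotation by $1/2$ fixes at most $4N^2m^{D/2}$ of the orbits in $S_0\cup S_1$. By \eqref{eq-action}, orbits in $S_0$ have action $-4\lambda+O(1)$, while orbits outside $S_0\cup S_1$ have action at least $-4\lambda+\varepsilon\lambda-O(1)$.

\subsection{The end of the proof of Theorem \ref{thm-aut}}

Pull $H$ back to $W\times F$ and extend it by zero to $X$. Add a small Morse function on $F$, cut off away from the support of $H$. Then make a much smaller generic perturbation, obtaining $H'$ such that $H'^{(2)}$ is nondegenerate.

Each orbit in $S_0\cup S_1$ gives one orbit for each critical point of the Morse function. We keep the names $S_0,S_1$ for the resulting sets. The signed count of $S_0$ is now $\pm\chi(F)I^4m^D$, and the upper bounds are multiplied by the number of critical points. All other orbits of $H'^{(2)}$ are close to orbits of $H^{(2)}$, so the action estimates persist.

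\medskip\noindent{\sc Step 1: a long anti-invariant bar.}
Let $A$ be the half rotation on $C=CF(H'^{(2)})$, as in \ref{F3}. Let $\widetilde\A$ be given by Lemma \ref{lma-energy} for $H^{(2)}$; it is rotation invariant. The matrices $Z$ with
\[
v(Z_{xy})\geq c\,|\widetilde\A(x)-\widetilde\A(y)|\quad\text{for all }x,y
\]
form a $T$-adically closed algebra $\mathcal B$. By \ref{F1} and Lemma \ref{lma-energy}, it contains $\del$ and $A$. It also contains the reduction $A_0$ of $A$ modulo $\mathfrak m$, which is a signed permutation covering the half rotation of orbits.

Since $A^2\simeq1$ and $\del\equiv0$ modulo $\mathfrak m$, we have $A_0^2=1$. The binomial series then defines a chain map $A'=A(A^2)^{-1/2}$ in $\mathcal B$, with $A'\simeq A$ and $A'^2=1$. The matrix $U=(1+A'A_0)/2$ is invertible in $\mathcal B$ and satisfies $A'U=UA_0$. So $U^{-1}\del U$ lies in $\mathcal B$ and commutes with $A_0$. On the $(-1)$-eigenspace of $A_0$ it computes the $(-1)$-eigenspace $V^-$ of $A$ on $H(C)$.

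This eigenspace of $A_0$ has one basis vector for each pair of orbits exchanged by the rotation, and at most one for each fixed orbit. Let $\mathcal P$ consist of the basis vectors from $S_0$ with the majority parity. Let $\mathcal O$ consist of the basis vectors from $S_0\cup S_1$ with the other parity. Then
\[
2(|\mathcal P|-|\mathcal O|)\geq|\chi(F)|\,I^4m^D-|S_1|-\mathrm{const}\cdot m^{D/2}.
\]
This is positive if $\varepsilon$ is small and $m$ is large. By the action estimates, Lemma \ref{lma-hall} applies with $E=c\varepsilon\lambda-O(1)$. Thus $T^eV^-\neq0$ for all $e<E$.

\medskip\noindent{\sc Step 2: roots of high order.}
Let $k$ be a power of two larger than the rank of $C$. Suppose that $\psi^k$ is generated by $\widehat H$, with $\|\widehat H-H'\|=\eps$. We may assume that $\psi^{2k}$ is nondegenerate. Let $\widehat V^-$ be the $(-1)$-eigenspace of the half rotation on the homology of $CF(\widehat H^{(2)})$. By \ref{F2} and \ref{F3} there are maps $f:V^-\to\widehat V^-$ and $g:\widehat V^-\to V^-$ whose two composites equal $T^{2\eps}$.

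If $H_\psi$ generates $\psi$, then $\widehat H^{(2)}$ and $H_\psi^{(2k)}$ differ by a doubled loop in $\Ham$. The action of this loop commutes with the half rotation. So rotation by $1/2k$ gives an operator $B$ on $\widehat V^-$ with $B^k=-1$.

Let $V_0=T^{2\eps}\widehat V^-$. The polynomial $x^k+1$ is irreducible over $\Q$, so $k$ divides $\dim_\Q V_0/\mathfrak mV_0$, which is the minimal number of generators of $V_0$. But $V_0\subset f(V^-)$, so $V_0$ needs at most $\operatorname{rank}C<k$ generators. Hence $V_0=0$.

It follows that $T^{4\eps}V^-=g(T^{2\eps}fV^-)=0$, so $4\eps\geq E$ by Step 1. We have shown that $d(\phi_{H'},\Pow_k)\geq E/4$ for all sufficiently large powers of two $k$. Since $E\to\infty$ with $m$, the theorem follows. \qed

\subsection{Proof of Corollary \ref{cor}}

We use the following consequence of Moser's argument. Suppose that complex hypersurfaces $Z_t\subset\C^{n+1}$ converge smoothly to $Z$ near a compact subset of $Z$, and that K\"ahler forms on a large ball converge to the standard one. These forms have converging primitives. So a neighbourhood of the compact set embeds symplectically into $Z_t$, by maps converging to the inclusion.

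We first find a smooth affine hypersurface $Z=\{P=0\}$, with $\deg P\leq d$, containing a pair of Lagrangians as in Theorem \ref{thm-aut}. If $n$ is odd and $d\geq3$, take $P=z_1^3+z_2^2+\dots+z_{n+1}^2-1$. This $A_2$ Milnor fibre contains two Lagrangian spheres meeting transversely once \cite{KS}.

If $d\geq n+2$, take $P=z_1\cdots z_{n+1}(1-\sum z_j)-t$ with $t>0$ small. The real points of $Z$ in the open standard simplex form a Lagrangian sphere $S$, because the logarithm of $P+t$ is strictly concave there. Dilate by $t^{-1/(n+1)}$ and let $t\to0$. Then $Z$ converges to $\{\prod z_j=1\}$, and $S$ converges to its positive real locus. This locus meets the Lagrangian torus $\{|z_j|=1\text{ for all }j\}$ transversely in one point. So for small $t$, the hypersurface $Z$ contains a Lagrangian torus $L_1$ with $L_1\cdot S=\pm1$. Let $L_2$ be its image under the Dehn twist in $S$. The Picard--Lefschetz formula gives $L_1\cdot L_2=\pm1$.

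Now choose sections $s_0,\dots,s_{n+1}$ of $\mathcal L$ such that the $z_j=s_j/s_0$ are local coordinates on $Y$, with the K\"ahler form standard at the origin. Then $s_0^dP(z/t')$ is a section of $\mathcal L^d$, and near the origin its zero set is $t'Z$. By Bertini's theorem, a slight perturbation of it defines a smooth divisor. Rescaling and letting $t'\to0$ shows that, for small $t'$, this divisor contains a pair of Lagrangians as in Theorem \ref{thm-aut}. All smooth divisors in $|\mathcal L^d|$ are symplectomorphic, since they form a connected family. \qed

\section{Discussion}\label{sec-disc}

The statement one would like is that $\pow(X)=+\infty$ for every closed symplectic manifold of positive dimension. Theorem \ref{thm-powers} proves it in dimension two, and in every dimension after multiplying by a torus $T^2$. We have not been able to prove or disprove it in general. Even Conjecture \ref{conj} would imply that $\Ham(X)$ always has infinite Hofer diameter, which is open.

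Our methods stop at two places. First, Sections \ref{sec-prod} and \ref{sec-count} need long finite bars in Hamiltonian Floer homology. These do not exist on $\C P^n$, where semisimplicity of quantum homology bounds their length \cite{Shel}. Section \ref{sec-sphere} avoids this obstacle by using braids, which are available only in dimension two. So $\C P^n$ for $n\geq2$, and $S^2\times M$ for general $M$, remain open.

Second, the order of the root in Theorem \ref{thm-aut} grows with the distance. The counting argument produces many long bars of nearly equal length, and does not control their number modulo a fixed $k$. We do not know whether $\pow_2$ is infinite for the quartic K3 surface.

\end{document}
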